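\documentclass{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\newcommand{\tr}{\mathop{\rm tr}\nolimits}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\pP}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\aA}{{\cal A}}
\newcommand{\DD}{{\cal D}}
\newcommand{\II}{{\cal I}}
\newcommand{\KK}{{\cal K}}
\newcommand{\NN}{{\cal N}}
\newcommand{\OO}{{\cal O}}
\newcommand{\PP}{{\cal P}}
\newcommand{\VV}{{\cal V}}
\newcommand{\hh}{{\mathfrak h}}
\newcommand{\lag}{\langle}
\newcommand{\rag}{\rangle}
\newcommand{\dd}{{\textup d}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
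\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Escape of all the mass to high frequencies for the cubic Schr\"odinger equation with multiplicative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\textbf{Abstract.} We describe the long-time behaviour of the cubic Schr\"odinger equation on a circle or an interval, driven by a real potential with a random amplitude. There is no damping, and the nonlinearity may have any sign and size. Under non-degeneracy assumptions which allow the noise to be scalar, smooth and arbitrarily small, we prove that the Dirac mass at zero is the only stationary measure in $L^2$. Almost surely, along a set of times of density one, every non-zero solution converges weakly to zero while keeping its $L^2$ norm, and all its Sobolev norms of positive order tend to infinity. The proof rests on an entropy version of Liouville's theorem in infinite dimension.}

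\tableofcontents

\section{Introduction}

This paper deals with the problem
\begin{align}
i\dot z&=-z''+V_0(x)z+\big(\beta(t)\cdot V(x)\big)z+\e|z|^2z,\label{E:nls}\\
z(0)&=z_0,\label{E:ic}
\end{align}
posed on the circle $\T=\R/2\pi\Z$, or on $(0,\pi)$ with the Dirichlet boundary condition. Here $V_0$ and $V=(V_1,\dots,V_d)$ are real Lipschitz functions, $\e\in\R$ is arbitrary, and
\begin{equation}\label{E:noise}
\beta(t)=\eta_k(t-k),\qquad k\le t<k+1,\quad k\ge0,
\end{equation}
with i.i.d.\ random variables $\eta_k$ in $L^2([0,1],\R^d)$. The $L^2$ norm is conserved, so the values $z(k)$ form a Markov chain on each sphere of $L^2$.

Nersesyan \cite{N1} proved that, for small $\e$ and a generic potential, each Galerkin approximation of the Dirichlet problem has a unique stationary measure on the unit sphere and is exponentially mixing. It is natural to ask whether the equation itself has a statistical equilibrium, and where the mass goes if it does not. We show that there is no equilibrium except $z=0$, and that the whole mass leaves every finite set of Fourier modes: for any $z_0\in L^2$ and $N\ge1$,
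$$
\frac1T\int_0^T\sum_{|k|\le N}|\hat z_k(t)|^2\,\dd t\to0\quad\text{almost surely as }T\to\infty.
$$

Most of the earlier work on this question concerns the linear equation. Growth of Sobolev norms under random potentials was obtained by Bourgain \cite{B99}, by Erdo\u gan, Killip and Schlag \cite{EKS}, and by Nersesyan \cite{N2}; see \cite{HSS} for recent work. In \cite{N3} it is shown that the linear equation has at most one stationary measure on the sphere, and existence is stated as an open problem. For $\e=0$, the escape of mass can be studied by spectral arguments of RAGE type, as in Pillet \cite{P}. These depend on the unitarity of the flow.

For nonlinear equations, the closest result is due to Duca and Nersesyan \cite{DN}. Using large values of the noise, they prove that trajectories on a torus are almost surely unbounded in regular Sobolev spaces. Unboundedness is compatible with the existence of a stationary measure, and it may be caused by an arbitrarily small part of the mass. Global controllability results have since been obtained in \cite{N4,N5}. The known mixing theorems for the nonlinear equation, such as \cite{DO,CXZ}, require damping. To our knowledge, neither the absence of stationary measures in $L^2$ nor the escape of the whole mass was known for (\ref{E:nls}) with $\e\neq0$.

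The idea of the proof is that noise produces entropy, and a Hamiltonian flow cannot remove it. In finite dimension this is a consequence of Liouville's theorem, and it belongs to the circle of ideas around Furstenberg's entropy and the invariance principle \cite{F,L,Bax,BRH}. In $L^2$ there is no volume, and we have no information on a hypothetical stationary measure $\mu$, not even a bound in a positive Sobolev space. We measure the entropy of $\mu$ at scale $\de$ by the information contained in a short piece of trajectory observed through a white noise of size $\de$. The argument has two parts.

First we show that the flow changes this quantity by an amount which is bounded uniformly in $\de$ and in the measure. The reason is a dispersive estimate: after averaging in time, the distortion of distances is of trace class. It follows that the Furstenberg entropy of $\mu$ is finite. Next, finiteness of the entropy and a controllability property of the linearised equation show that, at small scales, $\mu$ is almost invariant under translations along the sphere. The change of information then converges to a Fredholm determinant, which cancels because the flow is symplectic. Thus the Furstenberg entropy is zero, and $\mu$ is invariant under every control. This is impossible. Complete integrability is not used.

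The comparison of informations relies on the formula of Guo, Shamai and Verd\'u \cite{GSV} and on Gaussian interpolation of Sudakov--Fernique type. A related comparison for contractions is the entropic Kneser--Poulsen theorem of Aishwarya and Li \cite{AL}. Other borrowed ideas are indicated where they occur.

\bigskip\noindent\textbf{Notation}

\medskip\noindent
In the periodic case $H=L^2(\T,\C)$. In the Dirichlet case we extend the solutions to $\T$ as odd functions and the potentials as even functions, and $H$ is the odd part of $L^2(\T,\C)$. Integrals over $\T$ are normalised.\\
We set $(f,g)=\int f\bar g$ and $\lag f,g\rag=\Re(f,g)$. The space $H$ is viewed as a \emph{real} Hilbert space with norm $\|\cdot\|$, and $J$ is multiplication by $i$.\\
$S$ and $\B$ are the unit sphere and the closed unit ball of $H$.\\
$\hat f_k$ are the Fourier coefficients, $P_N$ is the projection to the modes $|k|\le N$, $U(t)=e^{it\partial_x^2}$, and $\lag k\rag=1+|k|$.\\
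$\VV$ is the real span of $V_1,\dots,V_d$.\\
$\PP(X)$ is the set of Borel probability measures on $X$, $\DD(\xi)$ is the law of $\xi$, and $\|\cdot\|_{var}$ is the total variation norm.\\
$\II(\xi;\zeta)$ is the mutual information, that is, the relative entropy of $\DD(\xi,\zeta)$ with respect to $\DD(\xi)\otimes\DD(\zeta)$.\\
$\|\cdot\|_{tr}$ and $\|\cdot\|_{HS}$ are the trace and Hilbert--Schmidt norms.

\section{Main result}

\subsection{Stationary measures and escape of mass}

We make one assumption on the noise and one on the potentials.

\begin{condition}\label{C:1}
We have $\E\|\eta_0\|_{L^2}^2<\infty$, and the vector space of all $g$ such that
\begin{equation}\label{E:dir}
\|\DD(\eta_0+\de g)-\DD(\eta_0)\|_{var}\to0\quad\text{as }\de\to0
\end{equation}
is dense in $L^2([0,1],\R^d)$.
\end{condition}

This holds for the decomposable noises of \cite{N1,N3} when all their coefficients are non-zero; see Section \ref{S:app}.

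\begin{condition}\label{C:2}
One of the following holds.
\begin{itemize}
\item[(a)] The problem is periodic and $\cos x,\sin x\in\VV$, or it is the Dirichlet problem and $\cos x\in\VV$.
\item[(b)] It is the Dirichlet problem, and there is $\phi\in\VV$ such that $\hat\phi_m\ne0$ for all large $m$, and $\phi'(x+a)\ne\phi'(x)$ a.e.\ on $\T$ for each $a\in2\pi\Q\setminus2\pi\Z$.
\item[(c)] It is the Dirichlet problem, and $\VV$ contains the function $\phi$ equal to $x$ on $[0,\pi]$.
\end{itemize}
\end{condition}

In case (a) we put $\phi=-\cos x$. Thus in all cases $\phi\in\VV$ and $\phi'\ne0$ a.e. Case (b) includes almost every polynomial of a given degree $k\ge2$.

\begin{theorem}\label{T:main}
Let Conditions \ref{C:1} and \ref{C:2} hold, and let $\e\in\R$. Then problem (\ref{E:nls})--(\ref{E:noise}) has the following properties.
\begin{itemize}
\item[(i)] The Dirac mass at zero is the only stationary measure in $\PP(H)$.
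\item[(ii)] For any $R,N,\sigma>0$ there are $C,c>0$ such that
$$
\pP\Big\{\frac1T\int_0^T\|P_Nz(t)\|^2\dd t>\sigma\Big\}\le Ce^{-cT}\quad\text{for all }T>0,\ \|z_0\|\le R.
$$
\item[(iii)] For any $z_0\in H\setminus\{0\}$, almost surely there is a set of times of density one along which, as $t\to\infty$,
$$
z(t)\rightharpoonup0\ \text{ weakly in }H,\qquad\|z(t)\|_{H^s}\to\infty\ \text{ for every }s>0.
$$
\end{itemize}
\end{theorem}

\begin{remark}
We do not know whether the exceptional set of times in (iii) can be removed. The proof gives no rate of growth of the Sobolev norms, and no power rate is valid in this generality; see Remark \ref{R:rate}.
\end{remark}

\subsection{Proof of Theorem \ref{T:main}}

Let us set
$$
\NN(f,g,h)=f\bar gh-(f,g)h-(h,g)f.
$$
After multiplying the solution by a time-dependent constant of modulus one, we may assume that $\int V_0=0$ and replace (\ref{E:nls}) by the Wick ordered equation
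\begin{equation}\label{E:wick}
i\dot z=-z''+Qz+\e\NN(z,z,z),\qquad Q=V_0+u(t)\cdot V,
\end{equation}
with $u=\beta$. This does not change $\|P_Nz(t)\|$. From now on we work with (\ref{E:wick}).

Let $E=L^2([0,10],\R^d)$. For $u\in E$, let $\Phi_u:H\to H$ be the map $z(0)\mapsto z(10)$. (Any integer greater than $3\pi$ would do.) Let $\eta$ be the restriction of $\beta$ to $[0,10]$, and let $\ell=\DD(\eta)$. By Condition \ref{C:1}, there is a countable dense set $E_0\subset E$ of vectors $g$ for which (\ref{E:dir}) holds with $\eta$ in place of $\eta_0$. As a consequence,
\begin{equation}\label{E:zero}
\text{a real-analytic function $F:E\to\R$ vanishing $\ell$-a.e.\ is identically zero.}
\end{equation}
Indeed, for $g\in E_0$ the quotient $\de^{-1}(F(\eta+\de g)-F(\eta))$ is zero with probability tending to one, so $\partial_gF=0$ a.e. By induction, all derivatives of $F$ vanish at almost every point.

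If $\mu\in\PP(S)$ is stationary for (\ref{E:wick}), its \emph{Furstenberg entropy} is
$$
\hh(\mu)=\II(\eta;\Phi_\eta(Z)),
$$
where $Z$ has law $\mu$ and is independent of $\eta$. The core of the paper consists of the next two lemmas, which are established in Section \ref{S:lem}.

\begin{lemma}\label{L:fin}
Under the hypotheses of Theorem \ref{T:main}, we have $\hh(\mu)<\infty$ for every stationary measure $\mu\in\PP(S)$.
\end{lemma}

\begin{lemma}\label{L:zero}
Under the same hypotheses, $\hh(\mu)<\infty$ implies $\hh(\mu)=0$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{T:main}]
\textbf{Step 1.} Suppose that $\mu\in\PP(S)$ is stationary for (\ref{E:wick}). By the lemmas, $\eta$ and $\Phi_\eta(Z)$ are independent, so $\Phi_u$ preserves $\mu$ for $\ell$-a.e.\ $u$. Hence
\begin{equation}\label{E:inv}
\int\|P_N\Phi_u(z)\|^2\mu(\dd z)=\int\|P_Nz\|^2\mu(\dd z)
\end{equation}
for $\ell$-a.e.\ $u$. The left-hand side is analytic in $u$ (Section \ref{S:cauchy}), so by (\ref{E:zero}) the equality holds for all $u\in E$.

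Take $u=0$ on $[0,10-\tau]$ and $u\cdot V=-n\phi/\tau$ on $[10-\tau,10]$. By Lemma \ref{L:kick}, $\Phi_u(z)\to e^{in\phi}\Phi_0(z)$ as $\tau\to0$. By Lemma \ref{L:osc}, this limit tends weakly to zero as $n\to\infty$. Thus the right-hand side of (\ref{E:inv}) vanishes for every $N$, which contradicts $\mu(S)=1$.

\vspace{6pt}\textbf{Step 2.} The substitution $z\to z/r$ only changes $\e$. Hence no sphere of positive radius carries a stationary measure, and in the rest of the proof we may assume $z_0\in\B$. The conditional measures of a stationary measure given the conserved quantity $\|z\|$ are stationary. So the Dirac mass at zero is the only stationary measure of (\ref{E:wick}).

With the weak topology, $\B$ is a compact metrisable space with the same Borel sets, and the chain is Feller on it by Proposition \ref{P:loc}(ii). The Bogolyubov--Krylov argument, applied to an arbitrary sequence of initial points, gives
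\begin{equation}\label{E:ces}
\sup_{z_0\in\B}\Big|\frac1n\sum_{k=0}^{n-1}\E_{z_0}f(z(k))-f(0)\Big|\to0\quad\text{as }n\to\infty
\end{equation}
for any weakly continuous $f:\B\to\R$. For $f(z)=\|P_Nz\|^2$ this is also a statement about (\ref{E:nls}), valid on any ball. Integrating it against the restriction of a stationary measure of (\ref{E:nls}) to a ball, we obtain (i).

\vspace{6pt}\textbf{Step 3.} Apply (\ref{E:ces}) to $f(z_0)=\E_{z_0}\int_0^1\|P_Nz(t)\|^2\dd t$. By the Markov property, there is $n$ such that the variables
$$
F_k=\frac1n\int_{kn}^{(k+1)n}\|P_Nz(t)\|^2\dd t\in[0,1]
$$
satisfy $\E(F_k\,|\,\eta_0,\dots,\eta_{kn-1})\le\sigma/4$ for all $k$ and $z_0\in\B$. The Azuma--Hoeffding inequality yields
$$
\pP\{F_0+\dots+F_{m-1}>m\sigma/2\}\le e^{-m\sigma^2/32}.
$$
Taking $m=\lceil T/n\rceil$ for $T\ge n$, we get (ii).

\vspace{6pt}\textbf{Step 4.} By (ii) and the Borel--Cantelli lemma, the time averages of the bounded function $\sum_N2^{-N}\|P_Nz(t)\|^2$ tend to zero almost surely. By the Koopman--von Neumann lemma, the function itself tends to zero along a set of density one. Since $\|z(t)\|_{H^s}^2\ge N^{2s}(\|z_0\|^2-\|P_Nz(t)\|^2)$, this proves (iii).
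\end{proof}

\section{Estimates for the flow}

Unless otherwise stated, constants depend only on $\e$, $V_0$ and $V$, and solutions of (\ref{E:wick}) take values in $\B$.

\subsection{The Cauchy problem}\label{S:cauchy}

We recall the $L^2$ theory of Bourgain \cite{B93}. His embedding $X^{0,3/8}\subset L^4(\R\times\T)$ gives $\|U(t)f\|_{L^4(\Delta\times\T)}\le C|\Delta|^{1/8}\|f\|$ for intervals with $|\Delta|\le1$. By duality and the Christ--Kiselev lemma \cite{CK}, a solution of $i\dot v+v''=F_1+F_2$ satisfies, for $t_0\in\Delta$,
\begin{align}
\|v\|_\Delta&:=\sup_{t\in\Delta}\|v(t)\|+|\Delta|^{-1/8}\|v\|_{L^4(\Delta\times\T)}\nonumber\\
&\le C\big(\|v(t_0)\|+\|F_1\|_{L^1(\Delta,L^2)}+|\Delta|^{1/8}\|F_2\|_{L^{4/3}(\Delta\times\T)}\big).\label{E:str}
\end{align}
The contraction principle and the conservation of norm show that (\ref{E:wick}) is globally well posed in $C(\R,H)\cap L^4_{loc}$ for $u\in L^1_{loc}$. The equation is polynomial, so $\Phi_u(z)$ and $\Phi_u^{-1}(z)$ are real-analytic in $(z,u)$. The radius of analyticity in $u$ and the corresponding bounds are uniform in $z\in\B$.

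If $z,y$ are two solutions with the same control, then $v=z-y$ satisfies
\begin{equation}\label{E:diff}
i\dot v=-v''+Qv+\e\big(\NN(v,z,z)+\NN(y,v,z)+\NN(y,y,v)\big).
\end{equation}
We consider this real-linear equation with arbitrary initial data $v(0)=\xi\in H$. For $y=z$ it is the linearisation of (\ref{E:wick}), and then we write $v(t)=L_t\xi$. By (\ref{E:str}), if $c_0>0$ is small, then
\begin{equation}\label{E:L4}
\|z\|_\Delta\le C,\quad\|v\|_\Delta\le C\|v(t_0)\|\qquad\text{whenever }\int_\Delta(1+|u|)\dd t\le c_0.
\end{equation}
The operators $\NN(\cdot,z,z)$ and $\NN(y,y,\cdot)$ are Hermitian, and $(\NN(y,v,z),\tilde v)$ is symmetric in $v,\tilde v$. Hence two solutions of (\ref{E:diff}) satisfy
\begin{equation}\label{E:en}
\frac{\dd}{\dd t}\lag v,\tilde v\rag=2\e\Im(\NN(y,v,z),\tilde v),\qquad\frac{\dd}{\dd t}\lag Jv,\tilde v\rag=0.
\end{equation}
The second equality and the conservation of norm give
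\begin{equation}\label{E:sym}
L_t^*JL_t=J,\qquad\lag L_t\xi,z(t)\rag=\lag\xi,z_0\rag.
\end{equation}

As in \cite{DN}, a short strong control acts by multiplication by a phase.

\begin{lemma}\label{L:kick}
Let $\psi\in\VV$, and let $u\cdot V=-\psi/\tau$ on $[0,\tau]$, with $\tau u$ a fixed vector. Then $(z(\tau),L_\tau\xi)\to(e^{i\psi}z_0,e^{i\psi}\xi)$ as $\tau\to0$, uniformly for $(z_0,\xi)$ in compact subsets of $\B\times H$.
\end{lemma}

\begin{proof}
The interval $[0,\tau]$ splits into a bounded number of pieces on which (\ref{E:L4}) holds. By (\ref{E:str}), deleting $V_0$ and the terms with $\e$ changes $z(\tau)$ and $L_\tau\xi$ by $O(\tau^{1/2})$. The remaining propagator $\exp(i\tau\partial_x^2+i\psi)$ is unitary. It converges strongly to $e^{i\psi}$, because the generators converge on the common core $C^\infty(\T)$.
\end{proof}

\subsection{Estimates localised in frequency}

Fix $\theta=1/100$ and $b=1/2+5\theta=11/20$. For a function $f(t,x)$ on $\R\times\T$, put $f_k(t)=e^{ik^2t}\hat f_k(t)$ and, for $j\in\Z$,
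\begin{gather*}
\|f\|_X^2=\sum_k\|f_k\|_{H^b}^2,\qquad[f]_j=\sup_k\lag k-j\rag^{-\theta}\|f_k\|_{H^b},\\
\alpha_j(f)^2=\sum_k\lag k-j\rag^{-1-4\theta}\|f_k\|_{H^b}^2,
\end{gather*}
where $H^b=H^b(\R)$. Thus $X=X^{0,b}\subset C(\R,L^2)\cap L^4$, and $\sum_j\alpha_j(f)^2\le C\|f\|_X^2$. Define $\|f\|_{X'}$ and $[f]'_j$ in the same way, with $H^{-1/4}$ instead of $H^b$. For a function $\xi$ of $x$ alone, put
$$
[\xi]_j=\sup_k\lag k-j\rag^{-\theta}|\hat\xi_k|.
$$
These norms are useful because they are finite on white noise, with moments bounded uniformly in $j$.

The following lemma is proved in the Appendix. Part (i) is in the spirit of the Fourier--Lebesgue estimates of \cite{GH}. Part (ii) is the source of the trace class property.

\begin{lemma}\label{L:multi}
(i) We have
\begin{gather*}
\|\NN(f^1,f^2,f^3)\|_{X'}\le C\|f^1\|_X\|f^2\|_X\|f^3\|_X,\\
[\NN(f^1,f^2,f^3)]'_j\le C[f^i]_j\prod_{i'\ne i}\|f^{i'}\|_X,\qquad i=1,2,3.
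\end{gather*}
If the three arguments stay bounded in $X$ and $\sup_k\|f^i_k\|_{H^b}\to0$ for one $i$, then $\NN(f^1,f^2,f^3)\to0$ in $X'$.

(ii) For $y,z,v,\tilde v\in X$ and $\psi\in H^b(\R)$,
$$
\Big|\int_\R\psi(t)\,(\NN(y,v,z),\tilde v)\,\dd t\Big|\le C\|\psi\|_{H^b}\sum_j\alpha_j(y)\alpha_j(z)[v]_j[\tilde v]_j.
$$
\end{lemma}

We call an interval $\Delta$ \emph{short} for the control $u$ if $\int_\Delta(1+|u|)^{4/3}\dd t\le c_0$. The constant $c_0$ will be decreased finitely many times.

\begin{proposition}\label{P:loc}
(i) Let $\Delta=[0,T]$ be short. A solution $z$ of (\ref{E:wick}) on $\Delta$ has an extension in $X$ which is bounded and continuous as a function of $z_0\in\B$. The solution of (\ref{E:diff}) with $v(0)=\xi$ has an extension in $X$ such that, for $t\in\Delta$ and $j\in\Z$,
\begin{gather}
[v]_j\le C[\xi]_j,\label{E:loc1}\\
\|U(-t)v(t)-\xi\|\le\tfrac12\|\xi\|,\qquad[U(-t)v(t)-\xi]_j\le\tfrac12[\xi]_j.\label{E:loc2}
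\end{gather}
The operator $\xi\mapsto v$ from $H$ to $X$ is norm-continuous in $(z_0,y_0)$.

(ii) For any control $u\in L^2_{loc}$ and any $t\ge0$, the map $z_0\mapsto z(t)$ is weakly continuous on $\B$.

(iii) Let $u=0$, let $z_0^n\in\B$, and let $\xi^n$ be bounded in $H$. Suppose that the Fourier coefficients of $z_0^n$ and $\xi^n$ tend to zero in $\ell^\infty$. Then $z^n(t)-U(t)z_0^n$ and $L^n_t\xi^n-U(t)\xi^n$ tend to zero in $C([0,2\pi],H)\cap L^4([0,2\pi]\times\T)$.
\end{proposition}

Without the potential, (ii) is a theorem of Oh and Sulem \cite{OS}; see also \cite{M}.

\begin{proof}
Let $\chi\in C_0^\infty(\R)$ be an even cut-off equal to one on $[-1,1]$. By Lemma~2.1 in \cite{GTV},
$$
\Big\|\chi(t/T)\int_0^tf\Big\|_{H^b}\le CT^{3/4-b}\|f\|_{H^{-1/4}},\qquad T\le1.
$$
Extend $Q$ by zero outside $\Delta$. Since $L^{4/3}\subset H^{-1/4}$ and $H^b\subset L^\infty$,
$$
\|(Qv)_k\|_{H^{-1/4}}\le C\sum_m\|\hat Q_m\|_{L^{4/3}}\|v_{k-m}\|_{H^b}.
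$$
The potentials belong to $H^1(\T)$, so $\sum_m\lag m\rag^\theta\|\hat Q_m\|_{L^{4/3}}\le C$. Write (\ref{E:diff}) as $v=\chi U\xi+\aA v$, where $\aA$ is the Duhamel operator multiplied by $\chi(t/T)$. By Lemma \ref{L:multi}(i), for $z,y$ in a fixed ball of $X$, the norm of $\aA$ is at most $CT^{1/5}$ with respect to $\|\cdot\|_X$ and to each $[\cdot]_j$. The same estimates solve the truncated form of (\ref{E:wick}) by contraction. This proves (i).

The norm $[\cdot]_0$ metrises the weak topology on $\B$. Applying (\ref{E:loc2}) to $v=z-y$ on consecutive short intervals, we get (ii).

For (iii), note that $z$ itself solves (\ref{E:diff}) with $y=0$. On a short interval we have $v-\chi U\xi=(1-\aA)^{-1}\aA(\chi U\xi)$. So it suffices to show that $\aA(\chi U\xi)\to0$ in $X$ when $\xi$ is bounded and $\sup_k|\hat\xi_k|\to0$. For the cubic terms this is Lemma \ref{L:multi}(i). A harmonic $e^{imx}$ of $V_0$ has $m\ne0$ and produces the components $\hat\xi_k1_\Delta(t)e^{im(2k+m)t}$. The $H^{-1/4}$ norm of $1_\Delta e^{im(2k+m)t}$ tends to zero as $|k|\to\infty$, so this contribution tends to zero in $X'$. We then sum over $m$. The hypothesis of (iii) is recovered at the end of the interval, and the argument can be iterated.
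\end{proof}

\section{Controllability results}

For $z_0\in S$ and $u,g\in E$, define
\begin{equation}\label{E:e}
e(z_0,u,g)=\frac{\dd}{\dd\de}\Big|_{\de=0}\Phi_{u+\de g}^{-1}(\Phi_u(z_0))=\int_0^{10}L_t^{-1}J\big(g(t)\cdot V\big)z(t)\,\dd t.
\end{equation}
These are the directions reached by the linearised control system, pulled back to time zero.

\begin{theorem}\label{T:con}
Let Condition \ref{C:2} hold and let $z_0\in S$. If $w\in H$ and $\lag w,e(z_0,u,g)\rag=0$ for all $u,g\in E$, then $w\in\R z_0$.
\end{theorem}

No regularity of $z_0$ is assumed. The proof uses large phases to switch off the nonlinearity. Transport by large phases appears in \cite{BP}, and the free flow at rational times is used for control in \cite{N5}. We begin with an elementary fact.

\begin{lemma}\label{L:osc}
Let $\psi:\T\to\R$ be Lipschitz and $f\in L^1(\T)$. If $\psi'\ne0$ a.e., then $\int e^{in\psi}f\to0$ as $n\to\infty$. If all level sets of $\psi'$ are null, then $\sup_k|\int e^{in\psi-ikx}f|\to0$.
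\end{lemma}

\begin{proof}
Let $k_n=0$ in the first case, and let $k_n$ be arbitrary in the second. Along a subsequence of any given subsequence, $(n\psi'-k_n)/(n+|k_n|)$ converges in $L^\infty$ to a function $g$ which is non-zero a.e. Products of $g$ with smooth functions are dense in $L^1$. For such $f$, the claim follows by integration by parts.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:con}]
\textbf{Step 1.} Let $\OO_T$ be the set of pairs $(z_0,\xi)\in S\times H$ such that
$$
\lag\psi z(t),L_t\xi\rag=0\quad\text{for all }\psi\in\VV,\ t\in[0,T)\text{ and all controls }u\in L^2.
$$
Write $w=J\xi$. By (\ref{E:sym}) and (\ref{E:e}), the hypothesis says that $(z_0,\xi)\in\OO_{10}$. The set $\OO_T$ is closed, and the map $(z_0,\xi)\mapsto(z(t),L_t\xi)$ sends $\OO_T$ into $\OO_{T-t}$ for any control. By Lemma \ref{L:kick},
$$
(z_0,\xi)\in\OO_T\quad\Longrightarrow\quad(z_0^n,\xi^n):=(e^{in\phi}z_0,e^{in\phi}\xi)\in\OO_T.
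$$
Let $z^n(t)$ and $v^n(t)$ be the solution and the linearised solution issued from $(z^n_0,\xi^n)$ with $u=0$. Put
$$
\rho=\Re(z_0\bar\xi),\qquad\Gamma(x,x')=z_0(x)\overline{\xi(x')}+\xi(x)\overline{z_0(x')}.
$$
We have
\begin{equation}\label{E:Gam}
\|\Gamma\|^2_{L^2(\T^2)}=2\|z_0\|^2\|\xi\|^2+2\Re\big((z_0,\xi)^2\big).
\end{equation}
By the equality case of the Cauchy--Schwarz inequality, $\Gamma=0$ implies $\xi\in i\R z_0$, which is our claim.

In Steps 2 and 3 we treat cases (a) and (b). In these cases all level sets of $\phi'$ are null. For (b), this is because a set of positive measure overlaps its small translates in positive measure. By Lemma \ref{L:osc}, Proposition \ref{P:loc}(iii) applies to $(z_0^n,\xi^n)$.

\vspace{6pt}\textbf{Step 2.} We show that $\rho=0$ for any pair in $\OO_T$ with $T>\pi$. Let $q\ge1$ be an integer, $s\in\R$, and $t_n=\pi/q+s/(2n)$. For $\psi\in\VV$, we have
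\begin{equation}\label{E:free}
\lag\psi U(t_n)z_0^n,U(t_n)\xi^n\rag\to0.
\end{equation}
A computation on exponentials gives
$$
\big(e^{-in\phi}U(-t)e^{imx}U(t)e^{in\phi}f\big)(x)=e^{imx+im^2t}e^{in(\phi(x+2mt)-\phi(x))}f(x+2mt).
$$
Take $t=t_n$. If $q$ divides $m$, the right-hand side converges in $L^2$ to $(-1)^me^{im(x+s\phi')}f$. Otherwise it is the product of a sequence convergent in $L^2$ and of $e^{in(\phi(x+a)-\phi(x))}$, with $a=2\pi m/q\notin2\pi\Z$. It then tends weakly to zero by Lemma \ref{L:osc}. Thus (\ref{E:free}) becomes
$$
\gamma_0+2\sum_{j\ge1}\gamma_{qj}=0,\qquad\gamma_m=(-1)^m\Re\Big(\hat\psi_m\int e^{im(x+s\phi')}\rho\Big),
$$
where $\sum|\gamma_m|<\infty$. Letting $q\to\infty$, we get $\gamma_0=0$. By inclusion and exclusion, the sum of $\gamma_{mj}$ over the $j\ge1$ with no prime factor below a given bound is zero. Letting the bound tend to infinity, we find $\gamma_m=0$ for each $m\ge1$.

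In the Dirichlet case, $\hat\psi_m$ and the integral in $\gamma_m$ are real by parity. In the periodic case we use both $\cos x$ and $\sin x$. We obtain
\begin{equation}\label{E:mom}
\int e^{imx}e^{is\phi'(x)}\rho(x)\dd x=0,\qquad s\in\R,
\end{equation}
for $m=1$ in case (a), and for all large $|m|$ in case (b).

In case (a), $e^{ix}\rho$ is orthogonal to all bounded functions of $\sin x$. Hence $e^{ix}\rho(x)=e^{-ix}\rho(\pi-x)$ a.e. As $\rho$ is real, it vanishes.

In case (b), differentiating (\ref{E:mom}) at $s=0$, we see that the functions $(\phi')^j\rho$, $j\ge0$, lie in one finite-dimensional space. So $p(\phi')\rho=0$ for a non-zero polynomial $p$, and again $\rho=0$.

\vspace{6pt}\textbf{Step 3.} Let $(z_0,\xi)\in\OO_{10}$. Since $10-2\pi>\pi$, Step 2 shows that $\Re(z^n\overline{v^n})=0$ on $[0,2\pi]\times\T$. By Proposition \ref{P:loc}(iii),
$$
2\Re\big(U(t)z_0^n\,\overline{U(t)\xi^n}\big)=\sum_{k,l}\Gamma^n_{kl}\,e^{i(k-l)x-i(k^2-l^2)t}\to0\quad\text{in }L^2([0,2\pi]\times\T),
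$$
where $\Gamma^n_{kl}=\hat z^n_{0,k}\overline{\hat\xi^n_l}+\hat\xi^n_k\overline{\hat z^n_{0,l}}$. As in Zygmund's $L^4$ inequality \cite{Z}, the pairs $(k-l,k^2-l^2)$ with $k\ne l$ are distinct. Hence $\sum_{k\ne l}|\Gamma^n_{kl}|^2\to0$. Also $\sum_k|\Gamma^n_{kk}|^2\le4\sup_k|\hat\xi^n_k|^2\to0$. The full sum equals (\ref{E:Gam}) for every $n$. Thus $\Gamma=0$.

\vspace{6pt}\textbf{Step 4.} Consider case (c), so that $\phi=|x|$ on $[-\pi,\pi]$. Let $z_\pm$ and $\xi_\pm$ be the products of $z_0$ and $\xi$ with the indicator functions of $\pm(0,\pi)\subset\T$. For $s\ge0$ and $t_n=s/(2n)$, estimates (\ref{E:str}) and (\ref{E:L4}) give $z^n(t_n)-U(t_n)z^n_0\to0$. Therefore
\begin{equation}\label{E:dip}
e^{in^2t_n}z^n(t_n)=e^{inx}z_+(x-s)+e^{-inx}z_-(x+s)+o(1)\quad\text{in }H,
\end{equation}
and similarly for $v^n$. For a pair in $\OO_T$, $T>0$, the limit of $\lag\phi z^n(t_n),v^n(t_n)\rag=0$ is $\int_0^\pi\phi(x+s)\rho(x)\dd x=0$. For $s=\pi-a$ with $a\in(0,\pi)$, we have $\phi(x+s)=\pi-|x-a|$. Differentiating twice in $a$, we get $\rho=0$.

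Applying this conclusion at time $t_n$, we obtain $\Re(z^n(t_n)\overline{v^n(t_n)})=0$. Multiply by $e^{-2inx}$, use (\ref{E:dip}), and pass to the weak limit in $L^1$. This gives
$$
z_+(x-s)\overline{\xi_-(x+s)}+\xi_+(x-s)\overline{z_-(x+s)}=0
$$
for all $s\ge0$ and a.e.\ $x$. So $\Gamma=0$ a.e.\ on $(0,\pi)\times(-\pi,0)$, and by oddness on $\T^2$.
\end{proof}

\section{Proof of Lemmas \ref{L:fin} and \ref{L:zero}}\label{S:lem}

\subsection{Information carried by a piece of trajectory}\label{S:info}

Let $\KK$ be a separable real Hilbert space, and let $W$ be a white noise on it, that is, a centred Gaussian family $W(h)$, $h\in\KK$, with covariance $\lag h,\tilde h\rag$. For $\nu\in\PP(S)$, a bounded Borel map $\Psi:S\to\KK$ and $\de>0$, set
\begin{equation}\label{E:Y}
Y=\de^{-1}\Psi(Z)+W,\qquad\II_\de(\Psi,\nu)=\II(Z;Y).
\end{equation}
Here $Z$ has law $\nu$ and is independent of $W$, and $Y$ is understood as the sequence of its coordinates in an orthonormal basis. The number $\II_\de(\Psi,\nu)$ is finite; see Section \ref{S:gauss}.

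Fix a control $u$, a short interval $\Delta=[0,T]$, and intervals $\Delta_0,\Delta_1\subset\Delta$ of length at least $\varkappa$. For $z\in S$, let $z(t)$ be the solution issued from $z$, and let $\Psi_i(z)$ be its restriction to $\Delta_i$, regarded as an element of
$$
\KK_i=L^2(\Delta_i,\dd t/|\Delta_i|;H).
$$

\begin{proposition}\label{P:bound}
For all $\nu\in\PP(S)$ and $\de>0$,
$$
|\II_\de(\Psi_1,\nu)-\II_\de(\Psi_0,\nu)|\le C\varkappa^{-1/20}.
$$
\end{proposition}

\begin{proof}
\textbf{Step 1.} For $z,y\in S$ and $\xi\in H$, let $B^i_{z,y}\xi\in\KK_i$ be the restriction of the solution of (\ref{E:diff}) with $v(0)=\xi$. Then $\Psi_i(z)-\Psi_i(y)=B^i_{z,y}(z-y)$. Define
$$
K_{z,y}=(B^1_{z,y})^*B^1_{z,y}-(B^0_{z,y})^*B^0_{z,y}.
$$
Let $\psi$ be the compactly supported primitive of $1_{\Delta_0}/|\Delta_0|-1_{\Delta_1}/|\Delta_1|$. Then $\lag K_{z,y}\xi,\tilde\xi\rag=\int\psi\,\frac{\dd}{\dd t}\lag v,\tilde v\rag\dd t$. The Fourier transform of $\psi$ is bounded by $C\min(1,|\la|^{-1},\varkappa^{-1}\la^{-2})$, so $\|\psi\|_{H^b}\le C\varkappa^{1/2-b}$. From (\ref{E:en}), Lemma \ref{L:multi}(ii) and (\ref{E:loc1}) we get
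\begin{equation}\label{E:K}
|\lag K_{z,y}\xi,\tilde\xi\rag|\le C\varkappa^{-1/20}\sum_j\alpha_j(z)\alpha_j(y)[\xi]_j[\tilde\xi]_j,\qquad\sum_j\alpha_j(z)^2\le C.
\end{equation}
Here $\alpha_j(z)$ is evaluated on the extension given by Proposition \ref{P:loc}(i).

\vspace{6pt}\textbf{Step 2.} For $s\in[0,1]$, put $\KK=\KK_0\oplus\KK_1$ and
$$
\Psi=(\sqrt{1-s}\,\Psi_0,\sqrt s\,\Psi_1),\qquad B_{z,y}=(\sqrt{1-s}\,B^0_{z,y},\sqrt s\,B^1_{z,y}).
$$
Let $Y$ be given by (\ref{E:Y}), and let $(Z',W')$ be a copy of $(Z,W)$ which is conditionally independent of it given $Y$. The two pairs are exchangeable. In particular, $W'$ is a white noise independent of $Z'$. With $\xi=(Z-Z')/\de$, we have
\begin{equation}\label{E:Xi}
\Xi:=W'-W=B_{Z,Z'}\,\xi\in\KK.
\end{equation}
All these objects depend on $s$ and $\de$. Formula (\ref{E:mmse}) of the Appendix reads
\begin{equation}\label{E:int}
\II_\de(\Psi_1,\nu)-\II_\de(\Psi_0,\nu)=\frac14\int_0^1\E\lag K_{Z,Z'}\xi,\xi\rag\,\dd s.
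\end{equation}

\vspace{6pt}\textbf{Step 3.} Define $M:\KK\to H$ by
$$
M(f_0,f_1)=\frac{\sqrt{1-s}}{|\Delta_0|}\int_{\Delta_0}U(-t)f_0(t)\dd t+\frac{\sqrt s}{|\Delta_1|}\int_{\Delta_1}U(-t)f_1(t)\dd t.
$$
By (\ref{E:loc2}), the operator $MB_{z,y}$ has an inverse $A_{z,y}$, whose norm is at most $2$ with respect to $\|\cdot\|$ and to each $[\cdot]_j$. Thus
$$
\xi=A_{Z,Z'}\zeta,\qquad\text{where }\zeta=M\Xi.
$$
Since $MM^*=1$, the family $MW:=W\circ M^*$ is a white noise on $H$. Put $\omega_j=[MW]_j$ and $\omega'_j=[MW']_j$, so that $[\zeta]_j\le\omega_j+\omega_j'$. For $p>1/\theta$,
\begin{equation}\label{E:om}
\E\,\omega_j^p\le C_p\sum_k\lag k-j\rag^{-p\theta}\le C_p'.
\end{equation}
Use exchangeability, the Cauchy--Schwarz inequality, and the independence of $\omega_j$ and $Z$:
\begin{align}
\E\,\alpha_j(Z)\alpha_j(Z')[\zeta]_j^2&\le4\,\E\,\alpha_j(Z)\omega_j^2\,\alpha_j(Z')\nonumber\\
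&\le4\big(\E\,\alpha_j(Z)^2\omega_j^4\big)^{1/2}\big(\E\,\alpha_j(Z')^2\big)^{1/2}\le C\,\E\,\alpha_j(Z)^2.\label{E:CS}
\end{align}
Summing over $j$ and using (\ref{E:K}) and (\ref{E:int}), we complete the proof.
\end{proof}

We record a by-product. Since $[Z-Z']_0\le2\de(\omega_0+\omega_0')$, and $Z,Z'$ both have the fixed law $\nu$,
\begin{equation}\label{E:ZZ}
\|Z-Z'\|\to0\quad\text{in probability as }\de\to0.
\end{equation}

\begin{proof}[Proof of Lemma \ref{L:fin}]
\textbf{Step 1.} Fix $\tau\le c_0/2$. Let $\Psi^*(z)$ be the restriction to $[0,\tau]$ of the solution issued from $z$ with zero control. The variable $Z_1=\Phi_\eta(Z)$ has law $\mu$. Put $Y=\de^{-1}\Psi^*(Z_1)+W$, with $W$ independent of $(\eta,Z)$. By the chain rule,
$$
\II_\de(\Psi^*,\mu)=\II((\eta,Z);Y)=\II(\eta;Y)+\int_E\II_\de(\Psi^*\circ\Phi_u,\mu)\,\ell(\dd u).
$$
Let $Z_1'$ be sampled from the conditional law of $Z_1$ given $Y$. Then $\II(\eta;Z_1')\le\II(\eta;Y)$, and $Z_1'\to Z_1$ in probability by (\ref{E:ZZ}). Lower semicontinuity of the mutual information gives
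\begin{equation}\label{E:h}
\hh(\mu)\le\liminf_{\de\to0}\int_Ed_\de(u)\,\ell(\dd u),\qquad d_\de(u)=\II_\de(\Psi^*,\mu)-\II_\de(\Psi^*\circ\Phi_u,\mu).
\end{equation}

\vspace{6pt}\textbf{Step 2.} Fix $u\in E$, extend it by zero to $\R$, and put $\Lambda=1+\|u\|_E$. Divide $[0,10]$ into consecutive intervals $\Delta_1,\dots,\Delta_n$, on each of which the integral of $(1+|u|)^{4/3}$ lies in $[\tau/2,\tau]$. Then $n\le C_\tau\Lambda^{4/3}$, and $|\Delta_i|\ge c_\tau\Lambda^{-4}$ by H\"older's inequality. Add $\Delta_0=[-\tau,0]$ and $\Delta_{n+1}=[10,10+\tau]$.

Let $\Psi^i(z)$ be the restriction to $\Delta_i$ of the solution with control $u$ and $z(0)=z$. Up to a translation of time, $\Psi^{n+1}=\Psi^*\circ\Phi_u$. Consider the chain
\begin{equation}\label{E:chain}
\Psi^*,\ \Psi^0,\ \Psi^1,\ \dots,\ \Psi^{n+1}.
\end{equation}
Any two neighbours are restrictions of one solution to two parts of a short interval. For the first pair, this is the solution with zero control on $[-\tau,\tau]$. Move the origin of time to the left end of that interval, and let $\nu$ be the image of $\mu$ at that moment. Proposition \ref{P:bound} applies to each pair and gives
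\begin{equation}\label{E:dom}
|d_\de(u)|\le C_\tau\Lambda^{4/3+1/5}\le C_\tau\Lambda^2.
\end{equation}
This bound is $\ell$-integrable, so $\hh(\mu)<\infty$.
\end{proof}

\subsection{The determinant}

We return to the setting of Proposition \ref{P:bound} and fix $z\in S$. Let $g_t=L_t^*L_t$. For an interval $\Delta'\subset\Delta$, let $G(\Delta')$ be the average of $g_t$ over $\Delta'$. Then
$$
K:=K_{z,z}=G(\Delta_1)-G(\Delta_0),\qquad G_s:=B_{z,z}^*B_{z,z}=G(\Delta_0)+sK,
$$
and $G_s\ge1/4$ by (\ref{E:loc2}). For an operator $G$, write $G^\sharp=J^{-1}GJ$.

\begin{lemma}\label{L:det}
We have $\|K\|_{tr}\le C\varkappa^{-1/20}$. The number
$$
D(\Delta')=\log\det\big(G(\Delta')G(\Delta')^\sharp\big)
$$
is well defined, satisfies $|D(\Delta')|\le CT^{9/20}$, and depends only on the restrictions of the solution and the control to $\Delta'$. Moreover,
\begin{equation}\label{E:det}
\int_0^1\tr(G_s^{-1}K)\,\dd s=\tfrac12\big(D(\Delta_1)-D(\Delta_0)\big).
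\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1.} Let $\{f_n\}$ be a finite orthonormal family, and let $\gamma_n$ be independent standard normal variables. Put $\xi=\sum\gamma_nf_n$ and $\tilde\xi=\sum\pm\gamma_nf_n$. For a suitable choice of signs,
$$
\sum_n|\lag Kf_n,f_n\rag|=\E\lag K\xi,\tilde\xi\rag.
$$
The Fourier coefficients of $\xi$ and $\tilde\xi$ are Gaussian with variance at most $2$, so $[\xi]_j$ and $[\tilde\xi]_j$ obey (\ref{E:om}). By (\ref{E:K}), the sum is at most $C\varkappa^{-1/20}$. Since $K$ is symmetric, this bounds its trace norm.

\vspace{6pt}\textbf{Step 2.} By (\ref{E:en}) and (\ref{E:L4}), $\|g_t-g_{t'}\|\le C|t-t'|^{1/2}$. Let $\Delta''$ be a half of an interval $\Delta'\subset\Delta$. Using Step 1 and the inequality $\|\cdot\|_{HS}^2\le\|\cdot\|\,\|\cdot\|_{tr}$, we get
$$
\|G(\Delta')-G(\Delta'')\|_{HS}^2\le C|\Delta'|^{1/2-1/20}.
$$
Summation over dyadic intervals shrinking to $t$ gives $\|g_t-G(\Delta)\|^2_{HS}\le CT^{9/20}$. By (\ref{E:sym}), $g_t^\sharp=g_t^{-1}$. Hence, for $G=G(\Delta')$,
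$$
GG^\sharp-1=-\frac1{2|\Delta'|^2}\int_{\Delta'}\int_{\Delta'}(g_t-g_{t'})(g_t-g_{t'})^\sharp\,\dd t\,\dd t'.
$$
The trace norm of this operator is at most $CT^{9/20}$, which is less than $1/2$ for small $c_0$. This defines $D(\Delta')$ and gives the bound.

\vspace{6pt}\textbf{Step 3.} A change of the initial time replaces $G$ by $L^*GL$ with $L$ symplectic. It therefore replaces $GG^\sharp$ by $L^*GG^\sharp(L^*)^{-1}$, which has the same determinant. Finally, $G_sG_s^\sharp$ is an invertible trace class perturbation of the identity, and
$$
\frac{\dd}{\dd s}\log\det(G_sG_s^\sharp)=\tr(G_s^{-1}K)+\tr\big((G_s^{-1}K)^\sharp\big)=2\tr(G_s^{-1}K).\qedhere
$$
\end{proof}

\subsection{Liouville's theorem at small scales}

Let $\nu\in\PP(S)$. A random pair $(Z,e)\in S\times H$ with $\DD(Z)=\nu$ is said to be \emph{tangent} to $\nu$ if there are random pairs $(Z_\de,e_\de)\in S\times H$ on the same probability space such that, as $\de\to0^+$,
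$$
\|\DD(Z_\de,e_\de)-\DD(Z,e)\|_{var}\to0,\qquad\frac{Z_\de-Z}\de\to e\ \text{ and }\ e_\de\to e\ \text{ a.s.}
$$
We call $\nu$ \emph{full} if the following holds: whenever a Borel field $w:S\to H$ satisfies $\lag w(Z),e\rag=0$ a.s.\ for every tangent pair, we have $w(z)\in\R z$ for $\nu$-a.e.\ $z$.

Let $F$ be a $C^1$ diffeomorphism of $H$ preserving the norm. It takes a tangent pair $(Z,e)$ to the pair $(F(Z),F'(Z)e)$, which is tangent to $F_*\nu$, and $F'(z)^*F(z)=z$. Hence the image of a full measure under the flow is full.

\begin{proposition}\label{P:liou}
In the setting of Proposition \ref{P:bound}, let $\nu$ be full. Then
\begin{multline*}
\limsup_{\de\to0}\Big|\II_\de(\Psi_1,\nu)-\II_\de(\Psi_0,\nu)-\frac14\int\big(D(\Delta_1)-D(\Delta_0)\big)\dd\nu\Big|\\
\le CT^{1/2}\int\big(T+\|z(\cdot)\|^4_{L^4(\Delta\times\T)}\big)\nu(\dd z).
\end{multline*}
\end{proposition}

\begin{proof}
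We fix $s$ and find the limit points of the integrand in (\ref{E:int}). We keep the notation of that proof. The operators $A,B,K,G_s$ are evaluated at $(Z,Z)$.

\vspace{6pt}\textbf{Step 1.} By (\ref{E:Xi}), all moments of $\lag\Xi,h\rag$ are bounded uniformly in $\de$ and $\|h\|\le1$. Fix an orthonormal basis of $\KK$ whose elements have finitely many Fourier modes in $x$. By weak compactness in $L^2(\nu)$, any sequence $\de\to0$ has a subsequence along which
\begin{equation}\label{E:Pi}
\tfrac12\E f(Z)\lag\Xi,h\rag\lag\Xi,\tilde h\rag\to\E f(Z)\lag\Pi(Z)h,\tilde h\rag
\end{equation}
for all bounded Borel $f$ and all $h,\tilde h$ in the span of the basis. Here $\Pi(z)$ is a non-negative symmetric matrix depending measurably on $z$. Until Step 4, we work along this subsequence.

For bounded continuous $f$, we have $f(Z)-f(Z')\to0$ in probability by (\ref{E:ZZ}). Expanding $\Xi=W'-W$ and using exchangeability, we get
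\begin{equation}\label{E:WW}
\E f(Z)W(h)W'(\tilde h)\to\E f(Z)\lag(1-\Pi(Z))h,\tilde h\rag.
\end{equation}
Conditional independence gives $\E f(Z)W(h)f(Z')W'(h)\ge0$. So $\Pi(z)$ is a bounded operator with $0\le\Pi\le1$. By density, (\ref{E:Pi}) and (\ref{E:WW}) hold for all bounded Borel $f$ and all $h,\tilde h\in\KK$.

\vspace{6pt}\textbf{Step 2.} Put $\Sigma=AM\Pi M^*A^*$. We claim that
\begin{equation}\label{E:Sig}
\Pi=B\Sigma B^*,\qquad\tfrac12\E\lag K_{Z,Z'}\xi,\xi\rag\to\E\tr(K\Sigma).
\end{equation}
As in (\ref{E:om}), for fixed $j$ we have $[\zeta-P_N\zeta]_j\to0$ in every $L^p$ as $N\to\infty$, uniformly in $\de$. By (\ref{E:K}), replacing $\xi=A_{Z,Z'}\zeta$ by $A_{Z,Z'}P_N\zeta$ changes $\E\lag K_{Z,Z'}\xi,\xi\rag$ by at most
$$
C_\varkappa\sum_j\E\,\alpha_j(Z)\alpha_j(Z')[\zeta]_j[\zeta-P_N\zeta]_j.
$$
Each term tends to zero as $N\to\infty$, uniformly in $\de$. So does the sum, since (\ref{E:CS}) provides a summable bound independent of $\de$. In the same way, for a basis vector $h$ we have $|\lag B_{z,y}\,\cdot\,,h\rag|\le C_h[\,\cdot\,]_0$. So the same replacement changes $\lag\Xi,h\rag=\lag B_{Z,Z'}\xi,h\rag$ by an amount which is uniformly small in $L^2$.

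For fixed $N$, the moments of $\|P_N\zeta\|$ are bounded. The operators $A_{z,y}$, $B_{z,y}$, $K_{z,y}$ are bounded and norm-continuous in $(z,y)$. By (\ref{E:ZZ}), we may therefore replace $Z'$ by $Z$ in their indices. What remains is a quadratic form in finitely many coordinates of $\zeta=M\Xi$, whose coefficients are bounded functions of $Z$. Its limit is given by (\ref{E:Pi}). This yields (\ref{E:Sig}) with $AP_NM\Pi M^*P_NA^*$ in place of $\Sigma$, up to errors vanishing as $N\to\infty$. Since $K$ is of trace class, we can let $N\to\infty$.

\vspace{6pt}\textbf{Step 3.} Let $(Z,e)$ be a tangent pair and $h\in\KK$. We show that
\begin{equation}\label{E:tan}
\lag(1-\Pi(Z))Be,h\rag=0\quad\text{a.s.}
\end{equation}
Take $W$ independent of $(Z,e)$ and of all $(Z_\de,e_\de)$, and take $(Z',W')$ conditionally independent of all these variables given $Y$. Let $f(z,e)$ be continuous, bounded, and zero for large $\|e\|$. Let $\varphi_\de$ be uniformly bounded Borel functions of the observation $Y$.

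For $r>0$, we have $\de^{-1}(\Psi(Z_{r\de})-\Psi(Z))\to rBe$ in $\KK$. The total variation distance between two shifts of $W$ is at most the distance between the shifts. Using the definition of a tangent pair and then the Cameron--Martin formula, we obtain
\begin{align*}
\E f(Z,e)\varphi_\de(Y)&=\E f(Z_{r\de},e_{r\de})\varphi_\de\big(\de^{-1}\Psi(Z_{r\de})+W\big)+o(1)\\
&=\E f(Z,e)\varphi_\de(Y+rBe)+o(1)\\
&=\E f(Z,e)\varphi_\de(Y)\exp\big(rW(Be)-r^2\|Be\|^2/2\big)+o(1).
\end{align*}
Subtract the left-hand side, divide by $r$, and let first $\de\to0$ and then $r\to0$. This gives
$$
\E f(Z,e)\varphi_\de(Y)W(Be)\to0.
$$
By truncation, this remains true if $\varphi_\de(Y)$ is only bounded in $L^4$. Choosing $\varphi_\de(Y)=\E(W(h)|Y)$, we get $\E f(Z,e)W(Be)W'(h)\to0$.

On the other hand, $e$ and $(W,W')$ are conditionally independent given $Z$. Expand $Be$ in the basis. The tail of the expansion of $f(Z,e)W(Be)$ is small in $L^2$ uniformly in $\de$, and (\ref{E:WW}) applies to each term. So the same limit equals $\E f(Z,e)\lag(1-\Pi)Be,h\rag$. As $f$ is arbitrary, (\ref{E:tan}) follows.

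\vspace{6pt}\textbf{Step 4.} Since $\nu$ is full, (\ref{E:tan}) shows that the range of $B^*(1-\Pi)$ is contained in $\R z$ for $\nu$-a.e.\ $z$. By (\ref{E:Sig}),
$$
G_s-G_s\Sigma G_s=B^*(1-\Pi)B=\la\,z\otimes z
$$
for some $\la=\la(z)$. This operator lies between $0$ and $G_s$. Hence $0\le\la\le m_s$, where $m_s=\lag G_s^{-1}z,z\rag^{-1}$. It follows that
$$
|\tr(KG_s^{-1})-\tr(K\Sigma)|=\la\,|\lag KG_s^{-1}z,G_s^{-1}z\rag|\le|\partial_s\log m_s|.
$$
This bound does not depend on the subsequence. The integrand in (\ref{E:int}) is uniformly bounded. By (\ref{E:Sig}), (\ref{E:det}) and Fatou's lemma, the upper limit in the proposition is at most
$$
\frac12\,\E\int_0^1|\partial_s\log m_s|\,\dd s.
$$

\vspace{6pt}\textbf{Step 5.} We have $m_s=\min\{\lag G_s\xi,\xi\rag:\lag\xi,z\rag=1\}$, so $m_s$ is concave in $s$. If $\lag\xi,z\rag=1$, then $\|L_t\xi\|\ge1$ by (\ref{E:sym}). Thus $m_s\ge1$. Put $w(t)=L_tz-z(t)$, which is orthogonal to $z(t)$. Testing with $\xi=z$ gives $m_s\le1+\sup_\Delta\|w\|^2$. Therefore
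$$
\frac12\int_0^1|\partial_s\log m_s|\,\dd s\le\sup_\Delta\|w\|^2.
$$
The function $w$ solves the linearised equation with zero initial value and source $2\e\NN(z,z,z)$. By (\ref{E:str}) and (\ref{E:L4}),
$$
\sup_\Delta\|w\|^2\le C\big(T+T^{1/8}\|z\|^3_{L^4(\Delta\times\T)}\big)^2\le CT^{1/2}\big(T+\|z\|^4_{L^4(\Delta\times\T)}\big).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:zero}]
\textbf{Step 1.} We first prove that $\mu$ is full. Let $Z_1=\Phi_\eta(Z)$. As $\hh(\mu)<\infty$, the law of $(Z_1,\eta)$ has a density with respect to $\mu\otimes\ell$. Hence, for $g\in E_0$,
$$
\|\DD(Z_1,\eta+\de g)-\DD(Z_1,\eta)\|_{var}\to0.
$$
Indeed, this follows from (\ref{E:dir}) if the density is bounded and continuous, and in general by approximating it in $L^1(\mu\otimes\ell)$. Apply the map $(z,u)\mapsto(\Phi_u^{-1}(z),u)$. With $Z_\de=\Phi_{\eta+\de g}^{-1}(Z_1)$, we get
$$
\|\DD(Z_\de,\eta+\de g)-\DD(Z,\eta)\|_{var}\to0.
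$$
In view of (\ref{E:e}), the pair $(Z,e(Z,\eta,g))$ is tangent to $\mu$, with $e_\de=e(Z_\de,\eta+\de g,g)$.

Let a field $w$ annihilate all tangent pairs. For $\mu$-a.e.\ $z$ and all $g\in E_0$, the analytic function $u\mapsto\lag w(z),e(z,u,g)\rag$ vanishes $\ell$-a.e. By (\ref{E:zero}) and the density of $E_0$, it vanishes for all $u,g\in E$. Theorem \ref{T:con} gives $w(z)\in\R z$.

\vspace{6pt}\textbf{Step 2.} Return to the chain (\ref{E:chain}) for a fixed $u$. All the measures $\nu$ which occur there are full, so Proposition \ref{P:liou} applies to each pair of neighbours, with $T\le2\tau$. By Lemma \ref{L:det}, the terms $D$ telescope, and the two remaining ones are $O(\tau^{9/20})$.

Each moment of time belongs to at most three of the short intervals used. Covering $[-1,11]$ by at most $C\Lambda$ intervals on which (\ref{E:L4}) holds, we see that $\|z\|^4_{L^4([-1,11]\times\T)}\le C\Lambda$. Thus
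$$
\limsup_{\de\to0}|d_\de(u)|\le C\tau^{9/20}+C\tau^{1/2}\Lambda,
$$
with $C$ independent of $\tau$ and $u$. By (\ref{E:h}), (\ref{E:dom}) and Fatou's lemma,
$$
\hh(\mu)\le C\tau^{9/20}\big(1+\E\|\eta\|_E\big).
$$
The left-hand side does not depend on $\tau$. Hence $\hh(\mu)=0$.
\end{proof}

\section{Application}\label{S:app}

We now specialise to the model whose Galerkin approximations are treated in Section 5 of \cite{N1}, with the cubic nonlinearity:
\begin{equation}\label{E:model}
i\dot z=-z''+\beta(t)V(x)z+\e|z|^2z,\qquad z(t,0)=z(t,\pi)=0.
\end{equation}
Here $V$ is a real polynomial, and $\beta$ is the scalar process (\ref{E:noise}) with
$$
\eta_k=\sum_{j\ge1}b_j\xi_{jk}g_j.
$$
We assume that $\{g_j\}$ is an orthonormal basis of $L^2([0,1],\R)$, that $b_j\ne0$ and $\sum b_j^2<\infty$, and that the $\xi_{jk}$ are independent, have densities depending only on $j$, and satisfy $\E\xi_{jk}^2=1$.

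\begin{theorem}\label{T:app}
Let $V(x)=x$, or let $V$ be a polynomial of degree at least two such that
\begin{equation}\label{E:poly}
|V'(0)|\ne|V'(\pi)|,\qquad V'(a)\ne0\ \text{ for all }a\in\pi\Q\cap(0,\pi).
\end{equation}
Then all the conclusions of Theorem \ref{T:main} hold for (\ref{E:model}) with any $\e\in\R$. In particular, they hold for almost every polynomial of a given degree $k\ge2$.
\end{theorem}

\begin{proof}
Each $g_j$ satisfies (\ref{E:dir}), because translations are continuous in $L^1(\R)$. This gives Condition \ref{C:1}. For $V=x$ we are in case (c) of Condition \ref{C:2}. Let us check (b) under (\ref{E:poly}). Integration by parts gives
$$
\pi\hat V_m=m^{-2}\big((-1)^mV'(\pi)-V'(0)\big)+O(m^{-4}),
$$
which is non-zero for large $m$. Let $p$ be the polynomial $V'$. Suppose that the odd periodic extension of $p|_{(0,\pi)}$ coincides, on a set of positive measure, with its translate by an element of $2\pi\Q\setminus2\pi\Z$. Then either $p(x+c)\equiv p(x)$ for some $c\ne0$, or $p(x)\equiv-p(c-x)$ for some $c\in2\pi\Q\cap(0,2\pi)$. The first identity is impossible for a non-constant polynomial. The second gives $p(c/2)=0$, contrary to (\ref{E:poly}). Finally, (\ref{E:poly}) excludes only countably many hyperplanes.
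\end{proof}

\begin{remark}\label{R:rate}
Choose $g_j\in C_0^\infty(0,1)$, uniformly bounded $\xi_{jk}$, and rapidly decreasing $b_j$. Then $\beta$ is smooth, all its derivatives are bounded on $\R_+$, and any finite number of them can be made as small as we wish. Theorem \ref{T:main} still applies. The same is true on the circle for the potential $\beta_1(t)\cos x+\beta_2(t)\sin x$, with two independent amplitudes of this kind. In that example, if $\e=0$ and $z_0\in H^s$, then $\|z(t)\|_{H^s}=O(t^\gamma)$ for every $\gamma>0$, by Bourgain's theorem on smooth bounded potentials \cite{B99}. So our hypotheses cannot imply a power rate in (iii).
\end{remark}

\section{Appendix}

\subsection{Proof of Lemma \ref{L:multi}}

\textbf{Step 1.} Let $\Omega=\{(p,q)\in\Z^2:pq\ne0\}\cup\{(0,0)\}$. By the definition of $\NN$,
\begin{equation}\label{E:four}
\NN(f^1,f^2,f^3)_k=\sum_{(p,q)\in\Omega}\pm\,e^{2ipqt}f^1_{k+p}\,\overline{f^2_{k+p+q}}\,f^3_{k+q},
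\end{equation}
with the minus sign only at $(0,0)$. On $\Omega$ we have $\lag pq\rag\le\lag p\rag\lag q\rag\le2\lag pq\rag$. In particular, any two of the four indices in (\ref{E:four}) differ by at most $2\lag pq\rag$.

For $r\in\{0,2\theta\}$ and any $F_{pq}\in H^b$, we claim that
\begin{equation}\label{E:orth}
\Big\|\sum_\Omega e^{2ipqt}F_{pq}\Big\|^2_{H^{-r}}\le C\sum_\Omega\lag pq\rag^{2\theta-2r}\|F_{pq}\|^2_{H^b}.
\end{equation}
Let $F_n$ be the sum of the $F_{pq}$ with $2pq=n$. We have $\lag\la\rag^{-r}\le\lag n\rag^{-r}\lag\la-n\rag^r$. Also $\sum_n\lag\la-n\rag^{2r-2b}\le C$, since $b-r>1/2$. By the Cauchy--Schwarz inequality,
$$
\lag\la\rag^{-2r}\Big|\sum_n\hat F_n(\la-n)\Big|^2\le C\sum_n\lag n\rag^{-2r}\lag\la-n\rag^{2b}|\hat F_n(\la-n)|^2,
$$
where the hat denotes the Fourier transform in $t$. Integrate in $\la$. By the divisor bound, $F_n$ has at most $C\lag n\rag^{2\theta}$ terms, and (\ref{E:orth}) follows.

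\vspace{6pt}\noindent\textbf{Step 2.} As $H^b$ is an algebra, (\ref{E:orth}) with $r=2\theta$ gives
\begin{equation}\label{E:tri}
\|\NN_k\|^2_{H^{-1/4}}\le C\sum_\Omega\lag pq\rag^{-2\theta}\|f^1_{k+p}\|^2_{H^b}\|f^2_{k+p+q}\|^2_{H^b}\|f^3_{k+q}\|^2_{H^b}.
\end{equation}
Summing over $k$, we get the first inequality in (i). For the second, bound the factor containing $f^i$ by $C\lag k-j\rag^{2\theta}\lag pq\rag^{2\theta}[f^i]_j^2$. The two other indices determine $(p,q)$, so the remaining sum is at most the product of two squared $X$ norms.

In the sum of (\ref{E:tri}) over $k$, the terms with $|pq|>n$ contribute $O(n^{-2\theta})$ when the arguments are bounded. Each of the finitely many other pairs $(p,q)$ contributes $O(\sup_k\|f^i_k\|^2_{H^b})$. This proves the last assertion of (i).

\vspace{6pt}\noindent\textbf{Step 3.} For (ii), we absorb $\psi$ into $y$, using $\alpha_j(\psi y)\le C\|\psi\|_{H^b}\alpha_j(y)$. We have to estimate
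$$
\sum_k\sum_\Omega\Big|\int e^{2ipqt}\,y_{k+p}\,z_{k+q}\,\overline{v_{k+p+q}}\;\overline{\tilde v_k}\,\dd t\Big|.
$$
We may replace the time Fourier transforms of the four factors by their moduli. In each integral the four time frequencies add up to $-2pq$, so one of them, $\la$, satisfies $\lag\la\rag^b\ge c\lag pq\rag^b$. The sum is thus bounded by four similar sums of non-negative terms. In each of them the weight $\lag pq\rag^{-b}$ is inserted, and one factor $f$ is replaced by $\lag i\partial_t\rag^bf\in L^2$.

Fix the index $j$ of that factor, so that $k$ is one of $j$, $j-p-q$, $j-p$, $j-q$. Apply the Cauchy--Schwarz inequality in $t$, and then (\ref{E:orth}) with $r=0$ to the product of the other three factors. Bound the $H^b$ norms of the components of $v$ and $\tilde v$ by $C\lag pq\rag^\theta[v]_j$ and $C\lag pq\rag^\theta[\tilde v]_j$. Since $2\theta-2b+4\theta=-1-4\theta$, each of the four sums is at most
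$$
C\sum_j[v]_j[\tilde v]_j\Big(\sum_{p,q}\sigma_p\sigma_q\|y_{k+p}\|^2_{H^b}\|z_{k+q}\|^2_{H^b}\Big)^{1/2},\qquad\sigma_p=\lag p\rag^{-1-4\theta}.
$$
For $k=j$ and $k=j-p-q$, the inner sum equals $\alpha_j(y)^2\alpha_j(z)^2$. For $k=j-p$, it equals
$$
\|y_j\|^2_{H^b}\sum_m(\sigma*\sigma)_m\|z_{j+m}\|^2_{H^b}\le C\alpha_j(y)^2\alpha_j(z)^2,
$$
because $\sigma*\sigma\le C\sigma$. The case $k=j-q$ is symmetric.\hfill$\square$

\subsection{The Gaussian channel}\label{S:gauss}

We have used the standard properties of mutual information: the chain rule, the data processing inequality, and lower semicontinuity under weak convergence of joint laws. We also need the following result of \cite[Theorem 2]{GSV}. If $X$ is a square-integrable random vector in $\R^n$ and $W$ is an independent standard Gaussian vector, then
$$
\frac{\dd}{\dd r}\II(X;\sqrt rX+W)=\frac12\E\big\|X-\E(X|\sqrt rX+W)\big\|^2.
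$$
In particular, $\II(X;X+W)\le\frac12\E\|X\|^2$.

Let $X=(X_0,X_1)$ be bounded. Applying this result conditionally on one of the two observations, we see that the partial derivatives of $\II(X;(\sqrt{r_0}X_0,\sqrt{r_1}X_1)+W)$ are one half of the mean square errors of $X_0$ and of $X_1$. They are continuous in $(r_0,r_1)$. Hence, for $Y_s=(\sqrt{1-s}\,X_0,\sqrt s\,X_1)+W$,
\begin{equation}\label{E:mmse}
\II(X;Y_1)-\II(X;Y_0)=\frac14\int_0^1\E\big(\|X_1-X_1'\|^2-\|X_0-X_0'\|^2\big)\dd s,
\end{equation}
where $X'$ is a conditionally independent copy of $X$ given $Y_s$.

The bound and formula (\ref{E:mmse}) extend to bounded random vectors in separable Hilbert spaces. Indeed, keep the first $n$ coordinates of each component and let $n\to\infty$. The informations increase to the information in the full observation, and the mean square errors converge boundedly by the martingale convergence theorem.

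\begin{thebibliography}{99}

\bibitem{AL} G. Aishwarya and D. Li. The Kneser--Poulsen phenomena for entropy. arXiv:2409.03664.

\bibitem{Bax} P. Baxendale. Lyapunov exponents and relative entropy for a stochastic flow of diffeomorphisms. \emph{Probab. Theory Related Fields}, 81:521--554, 1989.

\bibitem{BP} K. Beauchard and E. Pozzoli. Small-time approximate controllability of bilinear Schr\"odinger equations and diffeomorphisms. \emph{Ann. Inst. H. Poincar\'e C}, 2025.

\bibitem{B93} J. Bourgain. Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations, I. \emph{Geom. Funct. Anal.}, 3:107--156, 1993.

\bibitem{B99} J. Bourgain. On growth of Sobolev norms in linear Schr\"odinger equations with smooth time dependent potential. \emph{J. Anal. Math.}, 77:315--348, 1999.

\bibitem{BRH} A. Brown and F. Rodriguez Hertz. Entropy formula for Furstenberg entropy: invariance principle and exact dimensionality of contracting stationary measures. arXiv:2611.41798.

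\bibitem{CXZ} Y. Chen, S. Xiang and Z. Zhang. Exponential mixing for nonlinear Schr\"odinger equations perturbed by bounded degenerate noise. arXiv:2604.05911.

\bibitem{CK} M. Christ and A. Kiselev. Maximal functions associated to filtrations. \emph{J. Funct. Anal.}, 179:409--425, 2001.

\bibitem{DO} A. Debussche and C. Odasso. Ergodicity for a weakly damped stochastic non-linear Schr\"odinger equation. \emph{J. Evol. Equ.}, 5:317--356, 2005.

\bibitem{DN} A. Duca and V. Nersesyan. Bilinear control and growth of Sobolev norms for the nonlinear Schr\"odinger equation. \emph{J. Eur. Math. Soc.}, 27, 2025. arXiv:2101.12103.

\bibitem{EKS} M. B. Erdo\u gan, R. Killip and W. Schlag. Energy growth in Schr\"odinger's equation with Markovian forcing. \emph{Comm. Math. Phys.}, 240:1--29, 2003.

\bibitem{F} H. Furstenberg. Noncommuting random products. \emph{Trans. Amer. Math. Soc.}, 108:377--428, 1963.

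\bibitem{GTV} J. Ginibre, Y. Tsutsumi and G. Velo. On the Cauchy problem for the Zakharov system. \emph{J. Funct. Anal.}, 151:384--436, 1997.

\bibitem{GH} A. Gr\"unrock and S. Herr. Low regularity local well-posedness of the derivative nonlinear Schr\"odinger equation with periodic initial data. \emph{SIAM J. Math. Anal.}, 39:1890--1920, 2008.

\bibitem{GSV} D. Guo, S. Shamai and S. Verd\'u. Mutual information and minimum mean-square error in Gaussian channels. \emph{IEEE Trans. Inform. Theory}, 51:1261--1282, 2005.

\bibitem{HSS} A. Hannani, V. Sohinger and G. Staffilani. On the growth of Sobolev norms of solutions to linear Schr\"odinger equations with a random potential. arXiv:2611.40025.

\bibitem{L} F. Ledrappier. Positivity of the exponent for stationary sequences of matrices. In \emph{Lyapunov Exponents}, Lecture Notes in Math. 1186, 56--73. Springer, 1986.

\bibitem{M} L. Molinet. On ill-posedness for the one-dimensional periodic cubic Schr\"odinger equation. \emph{Math. Res. Lett.}, 16:111--120, 2009.

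\bibitem{N1} V. Nersesyan. Exponential mixing for finite-dimensional approximations of the Schr\"odinger equation with multiplicative noise. \emph{Dyn. Partial Differ. Equ.}, 6:167--183, 2009.

\bibitem{N2} V. Nersesyan. Growth of Sobolev norms and controllability of the Schr\"odinger equation. \emph{Comm. Math. Phys.}, 290:371--387, 2009.

\bibitem{N3} V. Nersesyan. Global approximate controllability for Schr\"odinger equation in higher Sobolev norms and applications. \emph{Ann. Inst. H. Poincar\'e C}, 27:901--915, 2010.

\bibitem{N4} V. Nersesyan. Approximate controllability in Sobolev spaces of periodic nonlinear Schr\"odinger equations with bilinear controls. arXiv:2611.29569.

\bibitem{N5} V. Nersesyan. Small-time global exact controllability of nonlinear Schr\"odinger equations on the circle with bilinear controls. arXiv:2611.29575.

\bibitem{OS} T. Oh and C. Sulem. On the one-dimensional cubic nonlinear Schr\"odinger equation below $L^2$. \emph{Kyoto J. Math.}, 52:99--115, 2012.

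\bibitem{P} C.-A. Pillet. Some results on the quantum dynamics of a particle in a Markovian potential. \emph{Comm. Math. Phys.}, 102:237--254, 1985.

\bibitem{Z} A. Zygmund. On Fourier coefficients and transforms of functions of two variables. \emph{Studia Math.}, 50:189--201, 1974.

\end{thebibliography}
\end{document}
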